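# Holmgren's theorem for classical solutions of nonlinear first order equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $C^1$ solutions of the Cauchy problem for a complex analytic first order equation are unique when there are two independent variables, and that this is false, even in a class $C^{1,\alpha}$, when there are three or more. Uniqueness holds in $n+1$ variables if $\alpha>n/(n+2)$.

## Introduction

Let $F(x,t,z,p)$ be holomorphic in a domain $\mathcal P\subset\mathbb C^{2n+2}$. For $x\in\mathbb R^n$ and $t\ge0$, consider the Cauchy problem
$$u_t=F(x,t,u,u_x),\qquad u(x,0)=u_0(x).\tag{0.1}$$
A *classical solution* is a complex valued function, of class $C^1$ up to $t=0$, that satisfies (0.1) at every point. Must two classical solutions with the same datum agree near the origin?

For linear equations the answer is given by Holmgren's theorem, and for real equations with real solutions by a theorem of Haar [Ha]. In general, the difference of two solutions satisfies a linear equation with complex, nonanalytic coefficients, and such equations may lack uniqueness (see [Z]). Baouendi, Goulaouic and Treves [BGT] obtained uniqueness for certain classes of nonlinear equations. Métivier [M1] proved it for every $F$ and solutions of class $C^2$, with $C^1$ sufficing in the quasilinear case. He later showed that it fails for smooth solutions of systems [M2]; see also [M3]. Thus, for fully nonlinear equations, the known theorem requires one more derivative than the equation contains. To our knowledge it has remained undecided whether any extra regularity is needed.

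We show that the answer depends on the dimension. If $n=1$, classical solutions are unique for every $F$ (Theorem 1.1). If $n\ge2$, every equation for which $F_{pp}$ has rank at least two admits affine data with infinitely many solutions in some class $C^{1,\alpha}$ (Theorem 4.1 and Corollary 4.3). In every dimension, $C^2$ may be replaced by $C^{1,\alpha}$ with $\alpha>n/(n+2)$ (Theorem 1.2). We do not determine the critical exponent for $n\geq 2$.

The uniqueness proofs use the approximation formula of Baouendi and Treves [BT], which was adapted to nonlinear equations in [M1]. For Hölder gradients we combine it with the quadratic commutator estimate of [CET] and [CDS]. For $C^1$ solutions we need a complex version of the fact, due to Dafermos [D] and to Alberti, Bianchini and Caravenna [ABC], that continuous solutions of a real scalar balance law produce no entropy. The counterexamples come from an iteration in the manner of Nash [N], Gromov [G], and De Lellis and Székelyhidi [DS].

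Section 1 proves Theorem 1.2 and reduces Theorem 1.1 to a family of conservation laws, which are established in Sections 2 and 3. Section 4 treats nonuniqueness.

## 1. Two uniqueness theorems

In both statements, $u^1$ and $u^2$ are classical solutions of (0.1), with the same datum, in a neighborhood of the origin in $\{t\ge0\}$.

**Theorem 1.1.** *If $n=1$, then $u^1=u^2$ near the origin.*

**Theorem 1.2.** *Let $n\geq1$. If $u^1_x$ and $u^2_x$ are Hölder continuous in $x$, uniformly in $t$, with exponent $\alpha>n/(n+2)$, then $u^1=u^2$ near the origin.*

We write $j=(x,t,u,u_x)$ for the jet of a solution. The first theorem depends on the following result. Its conclusion is just the chain rule when $u\in C^2$.

**Proposition 1.3.** *Let $n=1$ and let $u\in C^1$ satisfy the equation in an open subset of $\mathbb R^2$. If $\eta,q$ are holomorphic in $\mathcal P$ and $q_p=F_p\eta_p$, then, in the sense of distributions,*
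$$\partial_t(\eta\circ j)-\partial_x(q\circ j)=S\circ j,\qquad S=\eta_t+F\eta_z+(F_x+pF_z)\eta_p-q_x-pq_z.$$

We assume the Proposition for now and construct the kernel used in both theorems. After subtracting an affine function, the common jet at the origin is $0$. Put
$$\theta=dz-p\cdot dx-F\,dt,\qquad \mathcal H=\partial_t-F_p\cdot\partial_x+(F-p\cdot F_p)\partial_z+(F_x+pF_z)\cdot\partial_p .$$
Then $\theta(\mathcal H)=0$ and $i_{\mathcal H}d\theta=F_z\theta$, so the flow of $\mathcal H$ preserves the kernel of $\theta$. For small $s$, let $(Z,U,P)$ be the holomorphic first integrals of $\mathcal H$ that equal $(x,z,p)$ at $t=s$. On a fixed polydisc $\mathcal P_0$ about $0$ we have
$$|Z-x|\le M|t-s|,\qquad dU-P\cdot dZ=\nu\,\theta,$$
where $\nu$ is holomorphic. These functions and their first derivatives are bounded uniformly in $s$.

Choose $r,T>0$ with $MT\le r/4$ such that both jets lie in $\mathcal P_0$ for $|x|\le4r$, $0\le t\le T$. For real $|x_0|\le r$, $0<s\le T$ and $k\geq1$, set
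$$K=(k/\pi)^{n/2}e^{-k(Z-x_0)^2},\qquad \omega=K\,U\,dZ_1\wedge\dots\wedge dZ_n.$$
Then
$$d\omega=K\nu\,\theta\wedge dZ_1\wedge\dots\wedge dZ_n.\tag{1.1}$$
For real $(x,t)$ with $0\le t\le s$ we have
$$|K|\le k^{n/2}e^{kM^2T^2},\qquad\text{and}\qquad |K|\le k^{n/2}e^{-kr^2/2}\ \text{ if }|x|\ge2r.\tag{1.2}$$
At $t=s$, $K$ is the Gaussian $K_0=(k/\pi)^{n/2}e^{-k|x-x_0|^2}$. Fix $\chi\in C_c^\infty(\{|x|<3r\})$ equal to $1$ on $\{|x|\le2r\}$.

*Proof of Theorem 1.2.* Let $u$ be either solution. Let $u_\ell$ be its convolution in $x$ with an even, nonnegative mollifier of radius $\ell<r$. The jet $j_\ell$ of $u_\ell$ is the mollification of $j$. It is of class $C^1$, and its derivatives are $O(\ell^{\alpha-1})$; for the $t$-derivatives this follows from the equation.

Moreover $j_\ell^*\theta=R_\ell\,dt$, where $R_\ell=(F\circ j)_\ell-F\circ j_\ell$. Expand $F$ at $j_\ell(x,t)$. The linear term has mean zero, so $R_\ell=O(\ell^{2\alpha})$.

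Apply Stokes' formula to $\chi\,j_\ell^*\omega$ on $0\le t\le s$, for each of the two solutions, and subtract. The terms at $t=0$ cancel, and (1.1), (1.2) give
$$\Big|\int\chi K_0\,(u^1_\ell-u^2_\ell)(x,s)\,dx\Big|\le Ck^{n/2}\ell^{-n(1-\alpha)}\big(e^{-kr^2/2}+\ell^{2\alpha}e^{kM^2T^2}\big).$$
By hypothesis $\beta=2\alpha-n(1-\alpha)>0$. Take $\ell=e^{-kr^2/4n}$ and decrease $T$ so that $M^2T^2<\beta r^2/4n$. As $k\to\infty$, the right side tends to $0$ and the left side to $|u^1-u^2|(x_0,s)$. ∎

*Proof of Theorem 1.1.* Let $\Psi=\int_0^pKUZ_p\,dp$. The form $\omega-d\Psi$ has no $dp$ term, so
$$\omega-d\Psi=\eta\,dx+q\,dt+\gamma\,\theta$$
with holomorphic coefficients. By (1.1), the differential of the right side vanishes modulo $\theta$. Its $dp\wedge dx$, $dp\wedge dt$ and $dx\wedge dt$ components give, in turn, $\gamma=\eta_p$, $q_p=F_p\eta_p$ and $S=0$. At $t=s$ we have $\Psi=0$ and $\eta=K_0z$.

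Proposition 1.3 and continuity up to $t=0$ now yield, for either solution,
$$\int\chi K_0\,u(x,s)\,dx=\int\chi\,(\eta\circ j)(x,0)\,dx-\int_0^s\!\!\int\chi'\,(q\circ j)\,dx\,dt .$$
The first term on the right is the same for $u^1$ and $u^2$. The second is $O(k^{3/2}e^{-kr^2/2})$ by (1.2). Letting $k\to\infty$ gives $u^1(x_0,s)=u^2(x_0,s)$. ∎

## 2. Conservation laws at nondegenerate points

In this section and the next, $n=1$ and $v=u_x$. We substitute $z=u(x,t)$ in all functions. This makes $F$ a *regular* function of $(x,t,p)$, by which we mean that it is smooth in $p\in\mathbb C=\mathbb R^2$ and that it and all its $p$-derivatives are of class $C^1$.

Subscripts denote partial derivatives of functions of $(x,t,p)$. The symbols $\partial_x,\partial_t$ denote distribution derivatives after setting $p=v(x,t)$. Thus $\partial_tv=\partial_xF$. Put
$$\lambda=F_p=a+ib,\qquad \Gamma=\{(x,t,p):b=0\},\qquad \Omega=\{(x,t):b(x,t,v)\ne0\}.$$
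The equation is elliptic on $\Omega$, and $u$ is smooth there. Indeed, its difference quotients satisfy linear elliptic equations with equicontinuous coefficients and bounded right sides, so the $L^p$ and Schauder estimates apply.

Define formal derivatives $D_xg$, $D_tg$ of a regular function $g$ by the chain rule, starting from
$$D_xp=\xi,\qquad D_tp=\lambda\xi+F_x.$$
On $\Omega$ we take $\xi=\partial_xv$, so that these are the true derivatives. Off $\Omega$, the number $\xi\in\mathbb C$ is arbitrary. We write $g'=D_xg$ and $L=D_t-\lambda D_x$. If $g$ is holomorphic in $p$, then $Lg=g_t-\lambda g_x+F_xg_p$ is continuous.

A pair $(\eta,q)$ of regular functions is *admissible* if its differentials in $p$ satisfy $d_pq=a\,d_p\eta$ at the points of $\Gamma$. In that case
$$\Delta(\eta,q)=D_t\eta-D_xq$$
does not depend on the choice of $\xi$ off $\Omega$. When $\Delta(\eta,q)\in L^1_{loc}$, we define the *defect*
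$$\mathcal A(\eta,q)=\partial_t\eta-\partial_xq-\Delta(\eta,q).$$
The defect is linear, and it commutes with multiplication by $C^1$ functions of $(x,t)$. It vanishes on $\Omega$. It vanishes everywhere for $(p,F)$ and for pairs independent of $p$. Proposition 1.3 says that it vanishes for holomorphic pairs.

We need the following fact about real equations. For $\Phi=\Phi(w)$ and bounded $g$ it is in [ABC]; the version stated here is proved in the Appendix.

**Lemma 2.1.** *Let $w(x,t)$ be real and continuous, let $\Phi(x,t,w)$ be real and regular, and suppose that $g=\partial_tw-\partial_x\Phi\in L^1_{loc}$. If $\eta,q$ are regular functions of $(x,t,w)$ with $q_w=\Phi_w\eta_w$, then*
$$\partial_t\eta-\partial_xq=\eta_t-q_x+\eta_w(g+\Phi_x).$$

From now on, $h$ is a smooth nonincreasing function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. The next estimate holds up to the boundary of $\Omega$.

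**Lemma 2.2.** *Let $a_0(x,t)\in\mathbb R$ and $\phi(x,t)\in\mathbb R^N$ be of class $C^1$, and put*
$$\mu=\lambda-a_0=\sigma+ib,\qquad d=|\phi|,\qquad T=\partial_t-a_0\partial_x.$$
*Let $0<s\le1$ and $\kappa>0$. Suppose that*
$$|L\mu|\le C|\mu|^{1-s},\qquad|T\phi|\le C|\mu|\qquad\text{on }\Omega\cap\{d\le2\kappa|\mu|\}.$$
*Then $|\mu|^{s-1}b\mu'$, extended by zero outside $\Omega\cap\{d\le\kappa|\mu|\}$, belongs to $L^2_{loc}$.*

*Proof.* Write $L\mu=G=G_1+iG_2$. On $\Omega$,
$$\partial_t\sigma=a\sigma'-bb'+G_1,\qquad \partial_tb=ab'+b\sigma'+G_2.\tag{2.1}$$
Let $\chi(x,t)\geq0$ be a test function. Define functions of $(x,t,\sigma,b)$ by
$$\zeta=\chi\,h\big(d/(\kappa|\mu|)\big),\qquad \beta=(|b|-\epsilon)_+,\qquad B=\zeta^2|\mu|^{2s-2}\beta^2 .$$
After substitution, $B$ is a $C^1$ function with compact support in $\Omega$, so $\int dB\wedge d\sigma=0$. By (2.1), this identity reads
$$\int bB_b|\mu'|^2=-\int B_b(G_2\sigma'-G_1b')-\int\big[(B_t-aB_x)\sigma'+B_x(bb'-G_1)\big].\tag{2.2}$$

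Since $\zeta$ is nondecreasing in $|b|$, we have
$$bB_b\ge2s\,\zeta^2|\mu|^{2s-2}\beta|b|,\qquad 0\le B_b/b\le C|\mu|^{2s-2}.$$
Hence the first integrand on the right of (2.2) is bounded by
$$\tfrac12bB_b|\mu'|^2+\tfrac12(B_b/b)|G|^2\le\tfrac12bB_b|\mu'|^2+C.$$
The hypothesis on $\phi$ gives $|\zeta_t-a\zeta_x|+|\mu||\zeta_x|\le C$. So the second integrand is bounded by
$$C\zeta|\mu|^{2s-2}\beta^2\big(|\mu'|+|G|/|\mu|\big)\le\tfrac14bB_b|\mu'|^2+C.$$
Thus $\int bB_b|\mu'|^2$ is bounded independently of $\epsilon$, and we let $\epsilon\to0$. ∎

Taking $a_0=0$, $\phi=0$ and $s=1$, we obtain in particular
$$\mathbf 1_\Omega\, b\lambda'\in L^2_{loc}.\tag{2.3}$$

**Lemma 2.3.** *Near a point where $\lambda_p(x,t,v)\ne0$, every admissible pair has $\Delta\in L^1$ and zero defect.*

*Proof.* We may assume that $b=0$ at the point. Use $\lambda=a+ib$ as a coordinate in place of $p$, and write $L\lambda=G_1+iG_2$. Admissibility means that $q_a=a\eta_a$ and $q_b=a\eta_b$ when $b=0$. Therefore
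$$\Delta(\eta,q)=\eta_t-q_x+\eta_aG_1+\eta_bG_2+O(\mathbf 1_\Omega|b\lambda'|),$$
which is locally integrable by (2.3).

Suppose first that $\eta=q=0$ for $b=0$. Then $\eta=O(b)$ and $q-a\eta=O(b^2)$. By (2.1), on $\Omega$,
$$\eta\,\partial_tb-q\,b'=\eta(ba'+G_2)+(a\eta-q)b'=O\big(|b|(1+|b\lambda'|)\big).$$
Multiply the pair by $1-h(|b|/\epsilon)$, which localizes it to $\Omega$. The terms containing a derivative of the cutoff are bounded by $C(1+|b\lambda'|)\mathbf 1_{\{\epsilon\le|b|\le2\epsilon\}}$, so they tend to zero in $L^1$. Hence $\partial_t\eta-\partial_xq=\mathbf 1_\Omega\Delta$. Equivalently,
$$\mathcal A(\eta,q)=-\eta_b\,g_0,\qquad\text{where } g_0=\mathbf 1_{\Omega^c}G_2.$$

For a general admissible pair, let $(\eta^0,q^0)$ be its restriction to $b=0$, extended independently of $b$. This pair is admissible too, and by the case just treated,
$$\mathcal A(\eta,q)=\mathcal A(\eta^0,q^0)-\eta_b\,g_0 .\tag{2.4}$$

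Apply this to $(\hat\eta,\hat q)=c\,(p,F)$, with the constant $c$ chosen so that $\hat\eta_a=1$ at the given point. Its defect is zero and $\hat\eta_b=i\hat\eta_a$. Therefore
$$\mathcal A(\hat\eta^0,\hat q^0)=i\hat\eta^0_a\,g_0.\tag{2.5}$$
Take $w=\operatorname{Re}\hat\eta^0$ as a real coordinate in place of $a$, and set $\Phi=\operatorname{Re}\hat q^0$. Then $\Phi_w=a$, and $\partial_tw-\partial_x\Phi\in L^1_{loc}$ by (2.5).

By Lemma 2.1, every admissible pair independent of $b$ satisfies $\mathcal A(\eta^0,q^0)=\eta^0_w\,\mathcal A(w,\Phi)$. In other words,
$$\mathcal A(\eta^0,q^0)=\eta^0_a\,g_1,$$
where $g_1=\mathcal A(w,\Phi)/w_a$ is a real function that does not depend on the pair. Comparison with (2.5) gives $g_1=ig_0$. Both functions are real, so both vanish almost everywhere. The Lemma now follows from (2.4). ∎

## 3. End of the proof of Theorem 1.1

It remains to prove Proposition 1.3 without assuming $F_{pp}\neq0$. We may suppose that $\mathcal P$ is a polydisc. If $F_{pp}\equiv0$, then $\lambda$ is a $C^1$ function of $(x,t)$. By Friedrichs' lemma the mollifications of $v$ satisfy $Lv_\epsilon\to F_x$ in $L^1_{loc}$, and the chain rule passes to the limit. So assume that $F_{pp}\not\equiv0$.

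Fix a holomorphic pair $(\eta,q)$, let $\Sigma$ be the support of its defect, and suppose that $\Sigma\neq\emptyset$. On $\Sigma$ we have $b=0$ and, by Lemma 2.3, $\lambda_p=0$. We shall also use the following fact:
$$\text{a }C^1\text{ function that vanishes on }\Sigma\text{ near }m\in\Sigma\text{ has zero gradient at }m.\tag{3.1}$$
Otherwise, $\Sigma$ lies near $m$ in a regular $C^1$ curve $\{\varphi=0\}$. The defect has the form $\operatorname{div}W-S$ with $W$ and $S$ continuous, and it is unchanged when multiplied by $h(|\varphi|/r)$. As $r\to0$, this cutoff tends to $0$ in $L^1$ and its gradient stays bounded in $L^1$. Its gradient therefore tends to zero weakly as a measure. Hence the defect vanishes near $m$, which is absurd.

Write $\iota(x,t)=(x,t,u(x,t))$. We first find a point $m\in\Sigma$ and a holomorphic function $\pi(x,t,z)$ such that $v=\pi\circ\iota$ on $\Sigma$ near $m$. There are two alternatives.

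**(I)** Some derivative $\partial_p^k\lambda$, $k\ge1$, does not vanish identically on $j(\Sigma)$. Take the least such $k$, so that $k\geq2$, and a point $m\in\Sigma$ where this derivative is nonzero. Let $\pi$ be the nearby simple root of $\partial_p^{k-1}\lambda=0$.

**(II)** All these derivatives vanish on $j(\Sigma)$. Then a nonzero Taylor coefficient of $F_{pp}$ with respect to $p$ vanishes on $\iota(\Sigma)$. Differentiating it as often as needed, we obtain a holomorphic function $e(x,t,z)$ that vanishes on $\iota(\Sigma)$ and has $de\ne0$ at some point $\iota(m)$, $m\in\Sigma$. By (3.1), $e_x+e_zu_x=e_t+e_zu_t=0$ on $\Sigma$. So $e_z\ne0$ at $\iota(m)$, and we take $\pi=-e_x/e_z$. Since $\partial_x(e\circ\iota)=e_z(v-\pi)$, we also have $v=\pi$ almost everywhere on $\{e\circ\iota=0\}$ near $m$.

In both cases we work near $m$ and put
$$\rho=p-\pi,\qquad a_0=\operatorname{Re}\lambda|_{p=\pi},\qquad \mu=\lambda-a_0=\sigma+ib,\qquad T=\partial_t-a_0\partial_x.$$
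Let $\mathcal I$ be the ideal of real analytic germs at $\iota(m)\in\mathbb R^2\times\mathbb C$ whose composition with $\iota$ vanishes on $\Sigma$ near $m$. It has finitely many real generators. Let $\phi$ be the vector formed by their compositions with $\iota$, and put $d=|\phi|$. Every $g\in\mathcal I$ is $O(d)$ along $\iota$.

The equation gives
$$Tu=\big(F|_{p=\pi}-a_0\pi\big)+\int_0^\rho\mu\,d\rho.$$
So for $g\in\mathcal I$ we have $T(g\circ\iota)=\tilde g\circ\iota+O(|\int_0^\rho\mu\,d\rho|)$, with $\tilde g$ real analytic. On $\Sigma$ we have $\rho=0$, and the left side vanishes by (3.1). Thus $\tilde g\in\mathcal I$, and
$$|T(g\circ\iota)|\le C\Big(d+\Big|\int_0^\rho\mu\,d\rho\Big|\Big),\qquad g\in\mathcal I.\tag{3.2}$$

Finally, subtract from $(\eta,q)$ the pair
$$(\eta,q)|_{p=\pi}+\eta_p|_{p=\pi}\,\big(\rho,\,F-F|_{p=\pi}\big),$$
which has zero defect. We may then assume that
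$$\eta=O(\rho^2),\qquad q=a_0\eta+Q,\qquad Q=\int_0^\rho\mu\,\eta_p\,d\rho,\qquad \Delta(\eta,q)=O(\rho).$$
In each case we show that the defect vanishes near $m$, which contradicts $m\in\Sigma$.

**Case (II).** All Taylor coefficients of $\mu$ in $\rho$ belong to $\mathcal I$. By Krull's intersection theorem, $\mu$ lies in the ideal generated by $\mathcal I$ in the ring of real analytic germs in $(x,t,z,p)$. Hence $\mu$, $Q$ and $T\phi$ are $O(d)$.

Let $H=h(d/r)$. This function equals $1$ near $\Sigma$, so $(H\eta,Hq)$ has the same defect as $(\eta,q)$. Both components of this pair are $O(|\rho|\mathbf 1_{\{d\le2r\}})$, and so is
$$\Delta(H\eta,Hq)=H\Delta(\eta,q)+\eta\,TH-Q\,\partial_xH.$$
Since $e\in\mathcal I$, we have $\rho=0$ almost everywhere on $\{d=0\}$. All three functions therefore tend to $0$ in $L^1$ as $r\to0$, and the defect vanishes.

**Case (I).** Put $s=1/k$. Here
$$\mu=c\rho^k+\sum_{l<k}e_l\rho^l,\qquad e_l\in\mathcal I,$$
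where $c$ is holomorphic and does not vanish. By (3.2), $T\phi$ and the $Te_l$ are $O(d+|\rho|^{k+1})$.

Fix $\kappa>0$ small. Where $d\le2\kappa|\mu|$, the quantities $|\mu|$ and $|\mu_p|$ are comparable to $|\rho|^k$ and $|\rho|^{k-1}$. Also $L\rho$ and $Lc$ are bounded, and $Le_l=Te_l-\mu\,\partial_xe_l$. So on this set
$$|L\mu|\le C|\mu|^{1-s},\qquad |T\phi|\le C|\mu|,$$
and Lemma 2.2 applies.

For small $r$, define a function of $(x,t,\sigma,b)$ and a new pair by
$$H=h(|\mu|/r)\,h\big(2d/(\kappa r)\big),\qquad\psi=a\eta-q=\sigma\eta-Q,$$
$$\eta^r=H\eta+H_\sigma\psi,\qquad q^r=a\eta^r-H\psi .$$
On $\Gamma$ we have $H_b=0$ and $d_p\psi=\eta\,d_p\sigma$. It follows that $(\eta^r,q^r)$ is admissible.

We claim that $(\eta-\eta^r,q-q^r)$ has zero defect. Near $\Sigma$ this pair vanishes. On the set
$$A_r=\{r\le|\mu|\le2r,\ d\le\kappa r\}$$
we have $\lambda_p\neq0$, and Lemma 2.3 applies. Near any other point, the pair is $(\eta,q)$ times a $C^1$ function of $(x,t)$, and the point is not in $\Sigma$. This proves the claim, so $\mathcal A(\eta,q)=\mathcal A(\eta^r,q^r)$.

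On the support of $H$,
$$\rho=O(r^s),\qquad\eta=O(r^{2s}),\qquad\psi=O(r^{1+2s}),\qquad H_t-aH_x=O(1),\qquad H_x,H_\sigma=O(1/r).$$
In particular, $\eta^r$ and $q^r$ tend to zero uniformly. With $X=D_t-aD_x=L+ibD_x$, the product rule gives
$$\Delta(\eta^r,q^r)=H\Delta(\eta,q)+\eta\,XH+X(H_\sigma\psi)+\psi\,(D_xH-H_\sigma D_xa).\tag{3.3}$$
Off $A_r$, $H$ is locally independent of $\mu$, and (3.3) is $O(r^s)$.

On $A_r$, put $N=1+r^{s-1}|b\mu'|$. By Lemma 2.2, $\int_{A_r}N$ is bounded independently of $r$. Since $\mu'=\mu_p\rho'+O(1)$, we have
$$X\mu=O(r^{1-s}N),\qquad X\rho=O(N),\qquad Xe_l=Te_l-\sigma\,\partial_xe_l=O(r).$$
Write $Q=\rho^{k+2}Q_k+\sum_{l<k}e_l\rho^{l+2}Q_l$ with regular functions $Q_l$. As $X$ is a real derivation, we obtain
$$XH=O(r^{-s}N),\qquad XH_\sigma=O(r^{-1-s}N),\qquad X\psi=\eta X\sigma+\sigma X\eta-XQ=O(r^{1+s}N).$$
Finally, $H_b=O(|b|/r^2)$, so
$$D_xH-H_\sigma D_xa=H_x-H_\sigma\partial_xa_0+H_bb'=O(r^{-1-s}N).$$
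Every term of (3.3) is therefore $O(r^sN)$ on $A_r$. Thus $\Delta(\eta^r,q^r)\to0$ in $L^1$, and the defect vanishes. This proves Proposition 1.3 and, with it, Theorem 1.1. ∎

## 4. Nonuniqueness in three or more variables

Consider the following condition at a point of $\mathcal P$ with $(x,t)$ real:
$$\operatorname{Im}F_p\ne0,\quad\text{and some }\xi\in\mathbb R^n\text{ satisfies }\ \xi\cdot\operatorname{Im}F_p=0,\quad F_{pp}(\xi,\xi)\ne0.\tag{4.1}$$
It says that the linearized vector field is not real and has a real characteristic direction along which the equation is nonlinear. This can happen only if $n\ge2$.

**Theorem 4.1.** *Let $u^0$ be a smooth solution near the origin whose jet at the origin satisfies (4.1). There is $\alpha>0$ with the following property. For every small ball $B$ near the origin there are $C^{1,\alpha}$ solutions $u\ne u^0$, arbitrarily close to $u^0$ in $C^{1,\alpha}$, that equal $u^0$ outside $B$.*

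*Consequently, there are infinitely many germs at the origin of $C^{1,\alpha}$ solutions that equal $u^0$ for $t\le0$.*

Put $y=(x,t)$ and take $u-u^0$ as the unknown, which we again call $u$. The equation becomes $\mathcal E(y,u,\nabla u)=0$, where $\mathcal E(y,z,\zeta)$ is smooth in $y$, holomorphic in $(z,\zeta)$, and satisfies $\mathcal E(y,0,0)=0$. After modifying $\mathcal E$ for $y$ outside a small neighborhood of the origin, we may assume that it is defined for all $y\in\mathbb R^{n+1}$ and $|(z,\zeta)|\le\varepsilon_0$, and has bounded derivatives.

By (4.1) we may also assume that the real and imaginary parts of $\Lambda=\mathcal E_\zeta$ are uniformly independent, and that there is a smooth real unit vector $\xi(y,z,\zeta)$, with bounded derivatives, such that
$$\Lambda\cdot\xi=0,\qquad Q=\tfrac12\mathcal E_{\zeta\zeta}(\xi,\xi)\ \text{ is bounded away from }0.$$

For $u\in C_c^\infty$ with $|(u,\nabla u)|\le\varepsilon_0$, evaluate $\Lambda,\xi,Q$ along $(y,u,\nabla u)$ and put $R=\mathcal E(y,u,\nabla u)$. Given $0<\delta<1$ and $\omega\ge\delta^{-2}$, introduce the norms
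$$|Y|_y=\omega\big(|\xi(y)\cdot Y|+\delta|Y|\big),\qquad Y\in\mathbb R^{n+1}.$$
We say that $u$ is of *type $(\delta,\omega)$* if, for all $y$ and $Y$,
$$|R|\le\delta^2,\qquad|\partial_YR|\le\delta^2|Y|_y,\qquad|\partial_Y\nabla u|\le\delta|Y|_y .$$

**Lemma 4.2.** *There are constants $\gamma<1$, $M>1$, $C_0$ and $\delta_0>0$ with the following property. If $u$ is of type $(\delta,\omega)$, $\delta\le\delta_0$ and $|(u,\nabla u)|\le\varepsilon_0/2$, then there is a smooth $w$, supported in $\operatorname{supp}u$, such that $u+w$ is of type $(\gamma\delta,M\omega)$ and*
$$|\nabla^lw|\le C_0\,\delta\,\omega^{l-1},\qquad l=0,1,2.$$

*Proof.* Let $\epsilon>0$ be small. Put $\theta=\epsilon^3$ and $K=\theta^{-2}$, and assume that $\delta\le\theta$. The constants $C$ and those in the $O$ terms will not depend on $\epsilon$, $\delta$, $\omega$ or $u$.

*A covering.* Since $|Y|\le\delta|Y|_y$, we have $|\partial_Y(y,u,\nabla u)|\le C\delta|Y|_y$. Also, a change of $\xi$ by $e$ alters the norm by a factor of at most $1+|e|/\delta$. A continuity argument along segments gives the following. On the ball $\{y':|y'-y|_y\le4\theta\}$, the functions $\Lambda,\xi,Q$ vary by $O(\theta\delta)$, the function $R$ varies by $O(\theta\delta^2)$, and the norms vary by a factor $1+O(\theta)$.

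As in [Ho, §1.4], choose a maximal family of points $y_k$ in the compact set $A=\{|R|\ge\delta^2/2\}$ whose balls of radius $\theta/8$, each in its own norm, are disjoint. The balls of radius $\theta/2$ cover $A$. By comparison of volumes, each ball $B_k$ of radius $\theta$ meets fewer than $N_0=N_0(n)$ others. So we can choose integers $1\le n_k\le N_0$ that are distinct for distinct intersecting balls.

Take $\chi_k\in C_c^\infty(B_k)$ with values in $[0,1]$, equal to $1$ on the ball of radius $\theta/2$, whose derivatives of order $l\leq2$ are $O(\theta^{-l})$ in the norm $|\cdot|_{y_k}$. Then $\sum\chi_k^2\ge1$ on $A$. Since $R\ne0$ on $B_k$, we have $B_k\subset\operatorname{supp}u$.

*The perturbation.* Let $R_k,Q_k,\Lambda_k$ be the values at $y_k$. Choose $c_k$ with $Q_kc_k^2=R_k$, and put $\tau_k=Q_kc_k$. Both $|c_k|$ and $|\tau_k|$ are comparable to $\delta$. The independence of $\operatorname{Re}\Lambda$ and $\operatorname{Im}\Lambda$ provides real vectors
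$$\xi_k=\xi(y_k)+O(\delta)\qquad\text{with}\qquad\Lambda_k\cdot\xi_k=\tau_k.$$
If $B_k$ meets $B_l$, then $c_l=\varsigma_{kl}c_k+O(\theta\delta)$ with $\varsigma_{kl}=\pm1$ and $\varsigma_{kk}=1$. Hence $|n_k\tau_k\pm n_l\tau_l|\ge\delta/C$, except for $k=l$ with the minus sign. Let $\sum^*$ denote summation over all $k,l,\pm$ with $B_k\cap B_l\neq\emptyset$, omitting that exception.

Put $\vartheta_k=K\omega n_k\,\xi_k\cdot y$ and $w=\epsilon w_1+\epsilon^2w_2$, where
$$w_1=i\sum\chi_kc_k\frac{\sin\vartheta_k}{K\omega n_k},\qquad w_2=-\frac14\sum\nolimits^*(1-2\varsigma_{kl})\chi_k\chi_l\frac{R_k\sin(\vartheta_k\pm\vartheta_l)}{K\omega(n_k\tau_k\pm n_l\tau_l)} .$$
On $B_k$ we have $|\partial_Y\vartheta_k|\le CK|Y|_y$. Therefore
$$|w|\le C\delta/\omega,\qquad|\nabla w|\le C\delta,\qquad|\partial_Y\partial_{Y'}w|\le CK\frac\delta\omega|Y|_y|Y'|_y.\tag{4.2}$$
Moreover $|\operatorname{Re}\Lambda|_y+|\operatorname{Im}\Lambda|_y\le C\omega\delta$, so $\Lambda\cdot\nabla\chi_k=O(\omega\delta/\theta)$.

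*The new error.* With remainders $O(\theta\delta^2)$, we find
$$\Lambda\cdot\nabla w_1\approx iRh_1,\qquad \tfrac12\mathcal E_{\zeta\zeta}(\nabla w_1,\nabla w_1)\approx-Rh_2,\qquad\Lambda\cdot\nabla w_2\approx Rh_3,$$
where
$$h_1=\sum\chi_k\cos\vartheta_k,\qquad h_2=\sum\varsigma_{kl}\chi_k\chi_l\cos\vartheta_k\cos\vartheta_l,$$
$$h_3=-\tfrac14\sum\nolimits^*(1-2\varsigma_{kl})\chi_k\chi_l\cos(\vartheta_k\pm\vartheta_l).$$
These functions are real and bounded, and the product formula for cosines gives
$$h_1^2-2h_2+2h_3=-\tfrac12\sum\chi_k^2.$$
Since $w=O(\delta^3)$, Taylor's formula shows that the error $\tilde R$ of $u+w$ is
$$\tilde R=R\big(1+i\epsilon h_1+\epsilon^2(h_3-h_2)\big)+O(\epsilon^3\delta^2).$$
Consequently
$$|\tilde R|\le\Big(1-\frac{\epsilon^2}4\sum\chi_k^2\Big)|R|+C\epsilon^3\delta^2.$$
Fix $\epsilon$ small enough. Then $|\tilde R|\le\gamma^2\delta^2$ both on $A$ and off $A$, with $\gamma^2=1-\epsilon^2/8$.

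*The derivatives.* By (4.2),
$$|\partial_Y\nabla w|\le CK\delta|Y|_y,\qquad|\Lambda\cdot\partial_Y\nabla w|\le CK\delta^2|Y|_y,\qquad|\partial_Yw|\le C\delta^2|Y|_y.$$
The first derivatives of $\mathcal E$ change by $O(\delta)$ when $u$ is replaced by $u+w$. The chain rule then gives $|\partial_Y\tilde R|\le CK\delta^2|Y|_y$. The vector $\xi$ also changes by $O(\delta)$, so the norm attached to $u+w$ and $(\gamma\delta,M\omega)$ is at least $(M/C)|Y|_y$. Thus $u+w$ is of type $(\gamma\delta,M\omega)$ if $M$ is a sufficiently large multiple of $K$. ∎

*Proof of Theorem 4.1.* Choose $0<\alpha<1/2$ with $\gamma M^\alpha<1$. Fix a nonzero $\varphi\in C_c^\infty(B)$ with sufficiently small $C^1$ norm. For all small $\delta$, the function $\delta^2\varphi$ is of type $(\delta,\delta^{-2})$.

Apply Lemma 4.2 repeatedly. By interpolation, the successive corrections $w_m$, $m\geq0$, satisfy
$$\|w_m\|_{C^1}\le C\delta\gamma^m,\qquad\|w_m\|_{C^{1,\alpha}}\le C\delta^{1-2\alpha}(\gamma M^\alpha)^m,\qquad\|w_m\|_\infty\le C\delta^3(\gamma/M)^m.$$
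The first bound allows the iteration to continue indefinitely. The second gives a limit $u$, supported in $B$, with $\|u\|_{C^{1,\alpha}}\le C\delta^{1-2\alpha}$ and $\mathcal E(y,u,\nabla u)=0$. The third gives $u=\delta^2\varphi+O(\delta^3)$, so $u\not\equiv0$.

For the last assertion, take infinitely many disjoint balls in $\{t>0\}$ that converge to the origin, with perturbations whose $C^{1,\alpha}$ norms are summable. Any subfamily of these perturbations may be added to $u^0$. ∎

Few equations escape condition (4.1). Call a holomorphic function of $p$ *exceptional* if it is affine or has the form $G(\beta\cdot p)+\beta'\cdot p$ with $\beta,\beta'\in\mathbb R^n$. The Hessian of such a function has rank at most one.

**Corollary 4.3.** *Let $\mathcal P$ be a polydisc.*

*(a) Suppose that $F(x_0,t_0,z_0,\cdot)$ is not exceptional, for some $(x_0,t_0,z_0)$ with $(x_0,t_0)$ real. Then, for some affine datum on $t=t_0$ and some $\alpha>0$, the Cauchy problem has infinitely many germs of $C^{1,\alpha}$ solutions at $(x_0,t_0)$.*

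*(b) If $F=F(p)$, classical solutions are locally unique for all data if and only if $F$ is exceptional.*

*Proof.* For (a), it is enough to find $p$ at which (4.1) holds. The Cauchy–Kovalevskaya theorem then provides $u^0$, and Theorem 4.1 applies.

Suppose there is no such $p$. Since $F$ is not affine in $p$, there is a small ball on which $\operatorname{Im}F_p\ne0$ and $F_{pp}$ has constant positive rank. There the quadratic form $F_{pp}(\xi,\xi)$ is divisible by $\xi\cdot\operatorname{Im}F_p$. Its two linear factors, regarded as points of $\mathbb{CP}^{n-1}$, locally depend holomorphically on $p$. By Baire's theorem, one of them coincides with the real point $[\operatorname{Im}F_p]$ on a smaller ball. It is therefore a constant $[\beta]$. For real $\xi\perp\beta$, the holomorphic function $\xi\cdot F_p$ is then real, hence constant. So $F$ is exceptional, a contradiction.

In (b), necessity follows from (a). Affine $F$ are covered by Holmgren's theorem. For the other exceptional $F$, a real linear change of variables that preserves $t$ reduces the equation to $u_t=G(u_{x_1})$. Theorem 1.1 applies for each fixed $(x_2,\dots,x_n)$, and its proof gives a neighborhood that is locally independent of these parameters. ∎

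For variable coefficients and $n\geq2$, we do not know whether uniqueness always holds in $C^1$ when $F$ is exceptional in $p$ but not affine.

**Example.** The function $u^0=ix_1-t$ solves
$$u_t=u_{x_1}^2+u_{x_2}^2,\qquad u(x,0)=ix_1 .$$
Here $F_p=(2i,0)$, and (4.1) holds with $\xi=(0,1)$. This problem therefore has infinitely many germs of $C^{1,\alpha}$ solutions for some $\alpha>0$. By Theorem 1.2, it has only one if $\alpha>1/2$. If the term $u_{x_2}^2$ is dropped, Corollary 4.3 shows that classical solutions are unique for all data.

## Appendix

*Proof of Lemma 2.1.* We begin with a linear statement. Suppose that $\rho$ and $A$ are real and continuous, and that $\partial_t\rho-\partial_x(A\rho)=g\in L^1_{loc}$. We claim that
$$\partial_t|\rho|-\partial_x(A|\rho|)\in L^1_{loc}.\tag{A.1}$$
After multiplying $\rho$ by a cutoff and changing $g$ accordingly, we may assume that $\rho$, $A$ and $g$ have compact support.

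By Peano's theorem, a solution of $\dot\gamma=-A(\gamma,t)$ passes through every point. If $\gamma\le\tilde\gamma$ are two such curves, the increment of $\int_{\gamma(t)}^{\tilde\gamma(t)}\rho\,dx$ between two times equals the integral of $g$ over the region they enclose. This follows from Green's formula by mollification.

Let $\varphi\ge0$ be a test function and put $I(t)=\int\varphi|\rho|\,dx$. Take $t_0,t_1$ in either order, and set $\tau=|t_1-t_0|$. Choose points $x_k$ forming a partition, of mesh at most $\tau^2$, of a large interval. Take curves $\gamma_k$ with $\gamma_k(t_1)=x_k$. The maximum of two solutions is a solution, so these curves may be assumed ordered. If $D_k$ is the strip between $\gamma_{k-1}$ and $\gamma_k$, then
$$\Big|\int_{x_{k-1}}^{x_k}\rho(x,t_1)\,dx\Big|\le\int_{\gamma_{k-1}(t_0)}^{\gamma_k(t_0)}|\rho(x,t_0)|\,dx+\iint_{D_k}|g|.$$
For $x$ in the interval of integration on the right, uniform continuity of $A$ gives $x_k=x-(t_1-t_0)A(x,t_0)+o(\tau)$, uniformly. Multiply by $\varphi(x_k,t_1)$, sum over $k$, and refine the partition. We get
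$$I(t_1)-I(t_0)\le(t_1-t_0)\int\big((\varphi_t-A\varphi_x)|\rho|\big)(x,t_0)\,dx+\iint(\varphi+C\tau)|g|+o(\tau),$$
where the double integral is over the slab between the two times. Summing over fine partitions of the time axis, in both directions, gives
$$\Big|\iint(\varphi_t-A\varphi_x)|\rho|\Big|\le\iint\varphi|g|.$$
This proves (A.1).

Now work locally, where $c_0<w<c_1$. For $c\in(c_0,c_1)$, consider Kruzhkov's pair [K]
$$\eta^c=(w-c)_+,\qquad q^c=\big(\Phi(x,t,w)-\Phi(x,t,c)\big)\mathbf 1_{\{w>c\}} .$$
The function $\rho=w-c$ satisfies a linear equation as above. Its coefficient $A$ is the difference quotient of $\Phi$, and its right side is $g_c=g+\Phi_x(x,t,c)$. By (A.1), $\partial_t\eta^c-\partial_xq^c$ is a locally integrable function. It equals $g_c$ on the open set $\{w>c\}$ and $0$ on the open set $\{w<c\}$.

For all but countably many $c$, the set $\{w=c\}$ has measure zero, and then
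$$\partial_t\eta^c-\partial_xq^c=g_c\mathbf 1_{\{w>c\}}.$$
This is the asserted formula for $(\eta^c,q^c)$. The formula is stable under multiplication of the pair by $C^1$ functions of $(x,t)$. It holds trivially for $(w,\Phi)$ and for pairs independent of $w$. By Taylor's formula, $(\eta,q)$ differs by a combination of these trivial pairs from
$$\int_{c_0}^{c_1}\eta_{ww}(x,t,c)\,(\eta^c,q^c)\,dc.$$
Integration in $c$ completes the proof. ∎
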